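\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Arithmetic reflection groups in dimension $8$]{Classification of cocompact arithmetic reflection groups in dimension $8$ up to commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest dimension in which a compact hyperbolic Coxeter polyhedron is known is $8$; the example was found by Bugaenko in 1992. We compare the area of the boundary of a fundamental polyhedron with its volume and obtain an inequality for reflective hyperbolic lattices of rank $9$ over totally real fields. With its help we prove that every cocompact arithmetic reflection group in the eight-dimensional Lobachevsky space is commensurable with Bugaenko's group.
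\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
Let $K\subset\mathbb{R}$ be a totally real number field of degree $d$ and discriminant $D$, with ring of integers $\oo$. A vector space $V$ over $K$ with an inner product is \emph{admissible} if it has signature $(n,1)$ and is positive definite at all other real places of $K$. A \emph{hyperbolic lattice} of rank $n+1$ is a finitely generated $\oo$-module $L$ spanning such a space. We put $q(x)=(x,x)/2$.

The automorphisms of $L$ preserving each half of the cone $q<0$ form a discrete group $\OO'(L)$ of motions of the Lobachevsky space $\LL^n$, of finite covolume. For $n\ge4$ it is cocompact exactly when $K\ne\Q$. Let $W(L)$ be the subgroup generated by its reflections. Their mirrors cut $\LL^n$ into \emph{chambers}, and $\OO'(L)=W(L)\rtimes\Theta$, where $\Theta$ is the stabilizer of a chamber $P$. The lattice is \emph{reflective} if $\Theta$ is finite. In the cocompact case this means that $P$ is compact. By E.\,B.~Vinberg \cite{Vin67}, every arithmetic reflection group has finite index in $W(L)$ for some reflective $L$.

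Vinberg \cite{Vin84} proved that such groups exist only for $n<30$. V.\,V.~Nikulin \cite{Nik07} and I.~Agol, M.~Belolipetsky, P.~Storm and K.~Whyte \cite{ABSW} proved that they fall into finitely many commensurability classes. To list these classes is the central problem of the subject; see the survey \cite{Bel16}. Over $\Q$ much has been done, for instance by D.~Allcock \cite{All12}, R.~Scharlau and C.~Walhorn \cite{SW92}, I.~Turkalj \cite{Tur17}, F.~Esselmann \cite{Ess96} and, for anisotropic lattices of rank $4$, N.\,V.~Bogachev \cite{Bog19}. Over larger fields the existing classifications concern small rank and a fixed field, as in the work of A.~Mark \cite{Mark} and J.~Mcleod \cite{Mcl26}.

Cocompact examples are known only for $n\le 8$. The example in dimension $8$ is due to V.\,O.~Bugaenko \cite{Bug92}, who showed that the lattice
$$
L_B=E_8\oplus[-1-\sqrt5\,]
$$
over the integers of $\Q(\sqrt5)$ is reflective. Its chamber has $11$ facets. Recently A.~Kolpakov \cite{Kol26} lowered Vinberg's bound for cocompact arithmetic groups to $n\le15$.

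\subsection{Notation}
We write $[c]$ for a lattice spanned by one vector $x$ with $(x,x)=c$, and $[c]L$ for $L$ with its inner product multiplied by $c$. The sign $\oplus$ denotes an orthogonal sum, $L^*$ is the dual lattice, and $U$ is the binary lattice with $q=x_1x_2$. The symbols $A_k$, $D_4$, $E_8$, $H_3$, $H_4$ and $G=I_2(5)$ denote both Coxeter diagrams and the lattices spanned by their simple roots $e$, with $q(e)=1$.

For a prime $\p$ of $K$, let $N$ be its norm, $\varpi$ a uniformizer, and $L_\p$, $V_\p$ the completions. A local lattice of even rank $2k$ is \emph{regular} if $q$ is integral on it and its determinant is a unit. It is then either \emph{split}, that is, isomorphic to $U^k$, or the sum of $U^{k-1}$ and an anisotropic plane. It is split exactly when $(-1)^k\det$ is a square. A local lattice of odd rank is \emph{regular} if it is isomorphic to $U^k\oplus[2u]$ with $u$ a unit.

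\begin{definition}
A hyperbolic lattice $L$ of rank $9$ is reduced if for every $\p$
$$
L_\p=M_0\oplus[\varpi]M_1
$$
with $M_0$ and $M_1$ regular. We denote by $b=b_\p$ the smaller of their ranks and put $a=9-b$. The prime $\p$ is good if $b_\p=0$ and bad otherwise.
\end{definition}

Put $\sigma_k=\sigma_k(N)=(1-N^{-k})/(1-N^{1-k})$, and
$$
\lambda_\p=
\begin{cases}
\sigma_4 & \text{if } b=0,\\
\sigma_{\lfloor a/2\rfloor}\bigl(N^{-b/2}+N^{-a/2}(1+N^{-\lfloor b/2\rfloor})\bigr) & \text{if } b>0.
\end{cases}
$$
Finally, $h_2$ is the number of square classes of totally positive elements of $K$ that have even valuation at every prime.

\subsection{Main results}
We prove two theorems. The first supplies the finite list of candidates for the second.

\begin{theorem}\label{t1}
Every reduced reflective lattice of rank $9$ over a field $K\neq\Q$ satisfies
$$
D^4<37.11\cdot 237.5^{\,d-1}\,h_2\prod_\p\lambda_\p .
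$$
\end{theorem}

\begin{theorem}\label{t2}
Let $L$ be a reflective hyperbolic lattice of rank $9$ over a totally real field $K\ne\Q$. Then $K=\Q(\sqrt5)$, and $L\otimes K$ is similar to $L_B\otimes K$. Hence every cocompact arithmetic reflection group in $\LL^8$ is, up to conjugacy, commensurable with Bugaenko's group $W(L_B)$.
\end{theorem}

Thus the cocompact commensurability problem is solved in dimension $8$, with no assumption on the ground field or on the lengths of the roots. The theorem does not list the reflection groups inside Bugaenko's class, and it does not treat other dimensions. The proof uses neither Vinberg's algorithm nor a computer.

Several of the tools have predecessors. Mass formulas for definite lattices were applied to reflectivity in \cite{Ess96,Tur17}. In signature $(2,n)$, volumes of mirrors were compared with the covolume by S.~Ma \cite{Ma17}, following J.~Bruinier. J.~Raimbault \cite{Rai22} applied the isoperimetric inequality to Coxeter polyhedra. Passing to faces is a standard device \cite{Bug92,BK21}, and so is proving non-reflectivity by means of symmetries of the chamber.

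\section{The area of the mirrors and proof of Theorem \ref{t1}}

\subsection{The isoperimetric inequality}
A Busemann function on $\LL^8$ has gradient of length $1$ and Laplacian $7$. By the divergence theorem, every compact convex polyhedron $P\subset\LL^8$ satisfies
\begin{equation}\label{iso}
\vol_7(\partial P)>7\vol_8(P).
\end{equation}

\subsection{Siegel's formula}
For a local lattice $M$, push its Haar probability measure forward by $q$. Let $\delta(M,\alpha)$ be the density of the result at $\alpha\ne0$, with respect to the Haar measure in which $\oo_\p$ has mass $1$. Let $s_7=\pi^4/3$ and $s_8=32\pi^4/105$ be the volumes of the unit spheres of dimensions $7$ and $8$.

We use Siegel's theorem on indefinite forms \cite{Sie,Weil} in the following form. Let $M$ be a hyperbolic lattice of rank $9$, let $\Gamma$ have finite index in $\OO'(M)$, and let $\alpha\in K$ be totally positive. Then
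\begin{equation}\label{siegel}
\sum_x\frac{\vol_7(x^\perp/\Gamma_x)}{\vol_8(\LL^8/\Gamma)}
=s_7s_8^{d-1}D^{-4}\,\mathrm{N}_{K/\Q}(2\alpha)^{7/2}\prod_\p|\det M_\p|_\p^{1/2}\,\delta(M_\p,\alpha).
\end{equation}
Here $x$ runs over the $\Gamma$-orbits of vectors of $M$ with $q(x)=\alpha$, and $x^\perp$ is the corresponding hyperplane of $\LL^8$. No averaging over the genus is needed, because strong approximation holds for the spin groups of $V$ and of $x^\perp$.

\subsection{Roots of a reduced lattice}
Let $L$ be reduced. Denote by $L'_\p$ the sublattice of $L_\p$ consisting of the vectors whose $M_0$-component is divisible by $\varpi$. Equivalently,
$$
L'_\p=\{x\in L_\p \mid q(x)\in\p,\ (x,L_\p)\subset\p\}.
$$
With the form $q/\varpi$ it is isomorphic to $M_1\oplus[\varpi]M_0$.

\begin{lemma}\label{roots}
The reflection along a line of $V_\p$ preserves $L_\p$ if and only if the line contains either a vector $x\in L_\p$ with $q(x)$ a unit, or a vector $x\in L'_\p$ with $q(x)/\varpi$ a unit.
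\end{lemma}

\begin{proof}
For primitive $x\in L_\p$, the reflection preserves $L_\p$ exactly when $(x,L_\p)\subset q(x)\oo_\p$. This holds in both cases. Conversely, suppose that it holds and $q(x)\in\p$. Then $x\in L'_\p$, and the reflection preserves $L'_\p$. If $q(x)/\varpi$ were not a unit, the same argument applied to $L'_\p$ would give $x\in\varpi L_\p$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
For totally positive $\alpha$, define a lattice $M(\alpha)$ by $M(\alpha)_\p=\varpi^kL_\p$ if $v_\p(\alpha)=2k$, and $M(\alpha)_\p=\varpi^kL'_\p$ if $v_\p(\alpha)=2k+1$. Let $\alpha$ run over representatives of the totally positive square classes. By Lemma \ref{roots}, the vectors $x\in M(\alpha)$ with $q(x)=\alpha$ correspond bijectively to the cooriented mirrors of $L$.

Take $\Gamma=\OO'(L)$. The total volume of the cooriented mirrors modulo $\Gamma$ is $\vol_7(\partial P)/|\Theta|$, and the covolume of $\Gamma$ is $\vol_8(P)/|\Theta|$. Summing \eqref{siegel} over $\alpha$ gives
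\begin{equation}\label{ratio}
\frac{\vol_7(\partial P)}{\vol_8(P)}=8^d s_7s_8^{d-1}D^{-4}\sum_\alpha\prod_\p\kappa_\p(\alpha),
\end{equation}
where $\kappa_\p(\alpha)=|\alpha|_\p^{-7/2}\,|\tfrac12\det M(\alpha)_\p|_\p^{1/2}\,\delta(M(\alpha)_\p,\alpha)$. Write $\alpha=\varpi^vu$ with $u$ a unit, and let $r_i$ be the rank of $M_i$. Rescaling shows that
\begin{equation}\label{kappa}
\kappa_\p(\alpha)=
\begin{cases}
N^{-r_1/2}\,\delta(M_0\oplus[\varpi]M_1,u) & \text{if $v$ is even},\\
N^{-r_0/2}\,\delta(M_1\oplus[\varpi]M_0,u) & \text{if $v$ is odd}.
\end{cases}
\end{equation}
Let $\lambda^\circ_\p$ be the sum of the maxima over $u$ of these two expressions. At most $h_2$ classes $\alpha$ have prescribed parities of all valuations, so the sum in \eqref{ratio} is at most $h_2\prod\lambda^\circ_\p$.

We claim that $\lambda^\circ_\p\le\lambda_\p$. By symmetry we may take $r_0=a$. A regular lattice of rank $2k\ge4$ has density
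\begin{equation}\label{dens}
(1-\epsilon N^{-k})\sum_{j=0}^{v(\alpha)}(\epsilon N^{1-k})^j\le\sigma_k
\end{equation}
at $\alpha$, where $\epsilon=1$ if it is split and $\epsilon=-1$ otherwise. The density of an orthogonal sum is a convolution. Hence the first density in \eqref{kappa} is at most $\sigma_{\lfloor a/2\rfloor}$.

The second density vanishes if $b=0$. If $b>0$, the $M_1$-component $x_1$ must satisfy $q(x_1)\equiv u\pmod\p$. This has probability at most $N^{-1}(1+N^{-\lfloor b/2\rfloor})$. For fixed $x_1$, the density of the other summand is at most $N\sigma_{\lfloor a/2\rfloor}$. This proves the claim.

Since $8s_7/7<37.11$ and $8s_8<237.5$, the theorem follows from \eqref{iso} and \eqref{ratio}. Note that it also holds with $\lambda^\circ_\p$ in place of $\lambda_\p$. \qed

\section{Quadratic lattices}

We collect here the facts that will be used below. The general reference is \cite{OM}.

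\begin{proposition}\label{red}
Every admissible space of dimension $9$ that contains a reflective lattice contains a reduced reflective lattice.
\end{proposition}

\begin{proof}
Every compact subgroup of $O(V_\p)$ preserves a lattice $M_0\oplus[\varpi]M_1$ with regular $M_i$. This follows from the description of the building of $SO(V_\p)$ in \cite{BT}, which includes dyadic primes. Indeed, a compact subgroup fixes a vertex, or the midpoint of an edge joining two hyperspecial vertices, and these points are represented by such lattices. Replace $L_\p$ by an $O(L_\p)$-invariant lattice of this form at each of the finitely many primes where $L_\p$ is not regular. The new lattice is preserved by $W(L)$.
\end{proof}

A space $V_\p$ of dimension $9$ has Witt index $4$ or $3$. In the second case we call $\p$ \emph{ramified in $V$}. For a reduced lattice this happens exactly when the constituent $M_i$ of even rank is not split. In particular, ramified primes are bad.

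\begin{proposition}\label{par}
An admissible space of dimension $9$ has an even number of ramified primes. Two such spaces with no ramified primes are similar.
\end{proposition}

\begin{proof}
The ramified primes are those at which the even Clifford algebra does not split. At the real places this algebra is $M_{16}(\mathbb{R})$, so reciprocity gives the first assertion. For the second, a totally positive rescaling makes the determinants equal. The spaces are then isometric at every place, hence isometric.
\end{proof}

The space of $L_B$ has no ramified primes, since $E_8$ is split at every prime.

For the rest of this section let $K$ be $\Q(\sqrt2)$ or $\Q(\sqrt5)$. In these fields every ideal has a totally positive generator, and totally positive units are squares. After rescaling, we always assume that a reduced lattice has $\operatorname{rk}M_0=a$ and $\operatorname{rk}M_1=b$ at every prime. Fix totally positive generators of the primes. By Lemma \ref{roots}, each mirror is orthogonal to a \emph{root}, that is, a vector $e\in L$ such that $q(e)$ is a product of generators of distinct bad primes and $e\in L'_\p$ for every $\p\mid q(e)$.

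\begin{proposition}\label{genus}
The genus of such a lattice $L$ consists of one class. Let $S$ be a totally positive lattice of rank at most $7$, and suppose that a primitive embedding $S_\p\subset L_\p$ is given for every $\p$. Then there is a primitive embedding $S\subset L$ that is locally isomorphic to the given ones.
\end{proposition}

\begin{proof}
Each $L_\p$ has a summand $U$, so the spinor norms of its rotations include all units. The narrow class number of $K$ is $1$. Hence the genus has one spinor genus, and one class by strong approximation. The space of $S$ embeds in $V$ by the Hasse--Minkowski theorem. By Witt's theorem we can change $L$ at finitely many primes, within its genus, so that $S$ has the required position.
\end{proof}

We shall also need the area formula for arithmetic Fuchsian groups (see \cite{Bor81}) in the following special case.

\begin{proposition}\label{areaT}
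Let $T$ be a hyperbolic lattice of rank $3$ over the integers of $\Q(\sqrt5)$. Suppose that each $T_\p$ is similar either to a regular lattice, or to $M_0\oplus[\varpi]M_1$ with regular constituents of ranks $2$ and $1$. Put $w_\p=1$ in the first case. In the second case put $w_\p=(N+1)/2$ if $T_\p$ is isotropic, and $w_\p=(N-1)/2$ if not. Then
$$
\area(\LL^2/\OO'(T))=\frac{2\pi}{60}\prod_\p w_\p .
$$
The number of primes at which $T$ is anisotropic is odd.
\end{proposition}

Indeed, $\OO'(T)$ is the projectivized normalizer of an Eichler order of squarefree level, in a quaternion algebra ramified at one real place. Suppose that there are $k$ primes of the second kind. The group of units of norm $1$ has coarea $2\pi\zeta_K(-1)\prod(N\pm1)$, where $\zeta_K(-1)=1/30$, and has index $2^{k+1}$ in the normalizer.

\section{Methods of proving that a lattice is not reflective}

\subsection{Counting the corners of a two-dimensional face}\label{corners}
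Let $L$ be reduced over $\Q(\sqrt5)$. Let $R\subset L$ be a primitive totally positive sublattice of rank $6$, spanned by a simple system $e_1,\dots,e_6$ of the roots of $L$ lying in $R$. Put $T=L\cap R^\perp$, and let $F\subset\LL^8$ be the plane defined by $T$.

Extend the groups $O(T_\p)$ and $\OO'(T)$ by the identity on $R$. Let $\mathcal L$ be the finite set of lattices $\tilde L$ such that $\tilde L_\p\in O(T_\p)L_\p$ for all $\p$. They are all isomorphic to $L$, and they have the same roots in $R$.

Suppose that $L$ is reflective. The mirrors of each $\tilde L\in\mathcal L$ cut $F$ into compact polygons. Each polygon is a face of a chamber that has $e_1,\dots,e_6$ among its simple roots. A \emph{corner} is a lattice $\tilde L\in\mathcal L$ together with an angle of one of its polygons. A corner determines two further simple roots $s,s'$, and $e_1,\dots,e_6,s,s'$ form an elliptic diagram of rank $8$. Its angle $\theta$ is determined by the projections of $s$ and $s'$ to $R^\perp$.

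\begin{lemma}\label{GB}
If $L$ is reflective, then $A<B$, where
$$
A=\frac{|\mathcal L|\,\area(F/\OO'(T))}{2\pi},\qquad B=\sum\frac{\pi-\theta}{2\pi},
$$
and the sum is over the $\OO'(T)$-orbits of corners.

The number of orbits with a given Gram matrix of $e_1,\dots,e_6,s,s'$ is at most $\prod f_\p$. Here the eight vectors are fixed in $V$, and $f_\p$ is the number of lattices in $V_\p$ that have them as roots and are isomorphic to $L_\p$ by an isometry fixing $R$.
\end{lemma}

\begin{proof}
The number $2\pi A$ is the total area of all the polygons modulo $\OO'(T)$. A compact polygon has area $\sum(\pi-\theta)-2\pi$. Summing over the orbits of polygons, each weighted by the inverse order of its stabilizer, gives $A<B$.

For a corner with the given Gram matrix, there is a unique motion $g$ taking its eight roots to the fixed vectors. The lattice $g\tilde L$ is one of those counted by $\prod f_\p$. If two corners give the same lattice, they differ by an element of $\OO'(T)$.
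\end{proof}

\subsection{A point inside the chamber}

\begin{lemma}\label{point}
Let $L=\Lambda\oplus\oo t$ be reflective, where $\Lambda$ is totally positive and has no reflections. Let $g\in\OO'(L)$ have fixed space $S^\perp$, where $S\subset L$ is a primitive totally positive sublattice containing no root of $L$. Then $wS\subset\Lambda$ for some $w\in W(L)$.
\end{lemma}

\begin{proof}
No mirror passes through the point $t$, so $t$ lies inside a chamber $P$. The automorphism equal to $-1$ on $\Lambda$ and to $1$ on $t$ belongs to the stabilizer $\Theta$ of $P$ and fixes no other point. The finite group $\Theta$ has a fixed point, and therefore it fixes $t$.

No mirror contains the plane $S^\perp$, so this plane meets the interior of some chamber $w^{-1}P$. Then $wgw^{-1}\in\Theta$, and hence $wS$ is orthogonal to $t$.
\end{proof}

\section{Short list of candidate lattices}

From now on $L$ is a reduced reflective lattice of rank $9$ over $K\neq\Q$.

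\subsection{The ground field}

\begin{proposition}\label{field}
The field $K$ is $\Q(\sqrt2)$ or $\Q(\sqrt5)$.
\end{proposition}

\begin{proof}
For $N=2$ and $b=1,2,3,4$, the number $\lambda_\p$ is less than $0.90$, $0.74$, $0.64$, $0.71$, respectively, and it decreases with $N$. So $\lambda_\p\le\sigma_4$ for all $\p$, and
$$
\prod\lambda_\p\le\zeta_K(3)/\zeta_K(4)\le(\zeta(3)/\zeta(4))^d<1.111^d .
$$
Also $h_2\le2^{d-1}h$, where $h$ is the class number. Theorem \ref{t1} now gives
\begin{equation}\label{f1}
D^4<0.0782\cdot528^d\,h .
\end{equation}
Every ideal class contains an ideal of norm at most $m=(d!/d^d)\sqrt D$. Hence $h\le m^2\zeta(2)^d$, and
\begin{equation}\label{f2}
D^3<0.0782\cdot869^d\,(d!/d^d)^2 .
\end{equation}

For $d\ge5$, Odlyzko's bounds give $D>6^d$ (see \cite{Voi}, also for the tables of fields). This contradicts \eqref{f2}, because $0.0782\cdot4.03^d(d!/d^d)^2$ is less than $0.13$ at $d=5$ and decreases with $d$. For $d=2,3,4$, inequality \eqref{f2} gives $D<25$, $D<148$, $D<1125$, respectively. This leaves
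$$
D=5,\ 8,\ 12,\ 13,\ 17,\ 21,\ 24;\qquad 49,\ 81;\qquad 725 .
$$
All these fields have $h=1$, so \eqref{f1} leaves only $D=5,8,12,49$.

For $D=49$, the ratio of the right side of \eqref{f1} to the left is less than $2$. This field has units of all signatures, so $h_2=1$, and the right side may be divided by $4$. For $D=12$ the ratio is less than $1.06$. There is only one prime over $2$, so the right side may be divided by $\sigma_4(2)=15/14$. Both fields are thereby excluded.
\end{proof}

\subsection{Candidates over $\Q(\sqrt2)$}

\begin{proposition}\label{list2}
If $K=\Q(\sqrt2)$, then all odd primes are good, and the prime $\sqrt2$ is unramified in $V$ and has $b\le2$.
\end{proposition}

\begin{proof}
We have $2.152\prod\lambda^\circ_\p>1$. The product of $\sigma_4$ over the odd primes is less than $1.01$. A bad odd prime has $N\ge7$ and $\lambda_\p<0.38$. This is impossible, since $2.152\cdot1.01\cdot\frac{15}{14}\cdot0.38<1$. By Proposition \ref{par}, the prime $\sqrt2$ is therefore unramified, so the constituent of even rank is split. We now evaluate \eqref{kappa} at this prime using \eqref{dens}.

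Let $b=3$. Then $M_0=U^3$, and the first density is $7/8$. Exactly half of the vectors of $M_1$ have unit $q$, so the second density is at most $\sigma_3=7/6$. Hence $\lambda^\circ\le2^{-3/2}\cdot\frac78+2^{-3}\cdot\frac76<0.456$.

Let $b=4$. Then $M_0=U^2\oplus[2u]$ and $M_1=U^2$. The density of $U^2$ is $3/4$ at units and at most $3/2$ elsewhere. So the first density is at most $9/8$, and the second is $3/4$. Hence $\lambda^\circ\le2^{-2}\cdot\frac98+2^{-5/2}\cdot\frac34<0.414$.

Both cases are impossible, since $2.152\cdot1.01\cdot0.456<1$.
\end{proof}

\subsection{Candidates over $\Q(\sqrt5)$}
Put $\varphi=(1+\sqrt5)/2$ and $\rho=2+\varphi$. The primes of norms $4$, $5$, $9$ have the generators $2$, $\rho$, $3$. All other primes have $N\ge11$.

\begin{proposition}\label{list5}
Let $K=\Q(\sqrt5)$, and suppose that $V$ has a ramified prime. Then $b_\p\le1$ for $\p\ne2,\rho$, and $b_2\le2$. If $b_2=2$, then there are exactly two bad primes. Moreover, one of the following holds:
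\begin{enumerate}
\item[(a)] $b_\rho=1$, the prime $\rho$ is unramified, and all $b_\p\le1$;
\item[(b)] $b_\rho=1$, and $\rho$ is ramified;
\item[(c)] $b_\rho=0$, and there are exactly two bad primes;
\item[(d)] $b_\rho=2$, and the only other bad prime is $2$ or $3$, with $b=1$.
\end{enumerate}
Whenever there are exactly two bad primes, both are ramified.
\end{proposition}

\begin{proof}
There are at least two ramified primes, which gives the last assertion. Since $\zeta_K(3)/\zeta_K(4)<1.022$, Theorem \ref{t1} shows that the product of $\lambda_\p/\sigma_4$ over the bad primes exceeds $0.0693$. The table gives upper bounds for $\lambda_\p/\sigma_4$.
$$
\begin{array}{c|cccc}
 & N=4 & N=5 & N=9 & N\ge11\\ \hline
b=1 & 0.508 & 0.451 & 0.334 & 0.302\\
b=2 & 0.270 & 0.210 & 0.113 & 0.093\\
b\ge3 & 0.150 & 0.102 & 0.113 & 0.093
\end{array}
$$
A product of two or more entries for distinct primes can exceed $0.0693$ only if each entry is at least $0.210$. The entry $0.210$ can occur only in a product of two, with $0.508$ or $0.334$. A product of three or more must include $\rho$ and use only the first row. These statements give the proposition.
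\end{proof}

\section{Verification of non-reflectivity and proof of Theorem \ref{t2}}

\subsection{The field $\Q(\sqrt2)$}
Put $\varepsilon=1+\sqrt2$ and $\eta=2+\sqrt2$, and let $\p=(\sqrt2)$. We need the Barnes--Wall lattice in its form over $\Z[\sqrt2]$ (see \cite{NRS}). Let $M\subset\oo^2$ be spanned by $(\sqrt2,0)$ and $(1,1)$, and put
$$
\Lambda_0=[1/(2\eta)]\,M^{\otimes3}.
$$
The Gram matrix of the basis tensors shows that $\Lambda_0$ is unimodular and that $q$ is integral on it.

\begin{lemma}\label{BW}
The lattice $\Lambda_0$ has no reflections. It has a sublattice $\Lambda_1$ of index $2$ with no reflections, such that $(\Lambda_1)_\p\simeq U^3\oplus[\varpi]U$.
\end{lemma}

\begin{proof}
A reflection of $\Lambda_0$ would give a vector with $q=1$, that is, $x\in M^{\otimes3}\subset\oo^8$ with $\sum x_i^2=8+4\sqrt2$. Write $x=y+\sqrt2z$ with $y,z\in\Z^8$. Each basis tensor lies in $\Z^8$ or in $\sqrt2\,\Z^8$, so $y$ and $\sqrt2z$ lie in $M^{\otimes3}$. Their squared lengths are rational integers divisible by $4\eta$, hence by $8$, and add up to $8$. So one of them is zero. Then $\sum x_i^2$ is rational, a contradiction.

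Let $w$ be the sum of two basis tensors that differ in one factor. Then $q(w)=2$, and $w$ is primitive by the above. Put $\Lambda_1=\{x\in\Lambda_0\mid(x,w)\in\p\}$. The determinant of $\Lambda_0$ is a square, so $(\Lambda_0)_\p\simeq U^4$. Since $w$ is isotropic modulo $\p$, the lattice $\Lambda_1$ has the stated completion.

Consequently $\Lambda_1$ has exactly two unimodular overlattices on which $q$ is integral. One is $\Lambda_0$. The other contains the vector $w/\sqrt2$, which has $q=1$. They are not isomorphic, so every automorphism of $\Lambda_1$ preserves $\Lambda_0$.
\end{proof}

\begin{proposition}\label{no2}
There are no reflective lattices of rank $9$ over $\Q(\sqrt2)$.
\end{proposition}

\begin{proof}
The determinant of a candidate from Proposition \ref{list2} is $-2\varepsilon\eta^b$, up to the square of a unit. This determines its genus. By Proposition \ref{genus}, the candidates with $b=0,1,2$ are, respectively,
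$$
\Lambda_0\oplus[-2\varepsilon],\qquad\Lambda_0\oplus[-2\varepsilon\eta],\qquad\Lambda_1\oplus[-2\varepsilon].
$$
Let $t$ generate the last summand. We apply Lemma \ref{point}.

\emph{The cases $b=0$ and $b=2$.} Let $\Delta$ be spanned by the standard lattice $D_4\subset\oo^4$ and
$$
v=(1,0,0,0)+(1,1,1,1)/\sqrt2 .
$$
We have $(v,v)=3+\sqrt2$, and $\Delta$ is unimodular. Put $S=[2]\Delta$. All values of $q$ on $S$ are congruent to $0$ or $\varepsilon$ modulo $2$, so $q\ne1$ on $S$. On the other hand, in $S_\p$
$$
q\bigl(v+c(1,-1,1,-1)\bigr)=3+\sqrt2+2(c+2c^2).
$$
By Hensel's lemma this equals $-\varepsilon$ for some $c\in\oo_\p$. Hence $S_\p=[-2\varepsilon]\oplus S'$, with $S'$ of rank $3$.

Embed the first summand as $\oo_\p t$, and embed $S'$ primitively in $U^3$. At the odd primes $S$ is unimodular and embeds in $L$. Proposition \ref{genus} gives a primitive embedding $S\subset L$. Since $S_\p\cap L'_\p=\varpi S_\p$, the lattice $S$ contains no root of $L$. Since $S^*=\frac12S$, the map equal to $-1$ on $S$ and to $1$ on $S^\perp$ preserves $L$.

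By Lemma \ref{point}, $S^\perp$ contains an image $t'$ of $t$. For this vector $q(t')$ is a unit and $(t',L)\subset2\oo$. But locally $L\cap S^\perp$ lies in a summand $U^4$ or $U^3\oplus[\varpi]U$, which has no such vector. This is a contradiction.

\emph{The case $b=1$.} Let $\omega$ be a primitive cube root of unity, $\vartheta=\omega-\bar\omega$, and $\mathcal E=\oo[\omega]$. Let $\langle\ ,\ \rangle$ be the standard Hermitian form on $\mathcal E^3$. Put $v=(1,1,1+\vartheta\sqrt2)$, so that $\langle v,v\rangle=9$, and
$$
S=\{x\in\mathcal E^3\mid x_1+x_2+x_3\in\vartheta\mathcal E\}+\mathcal E\,v/\vartheta .
$$
This neighbour of $\mathcal E^3$ is a unimodular Hermitian lattice in the genus of $\mathcal E^3$. With $q(x)=\langle x,x\rangle$ it is an $\oo$-lattice in the genus of $A_2^3$.

We claim that $q\ne1$ on $S$. This is clear on $S\cap\mathcal E^3$. Any other vector is $y/\vartheta$, where $y\in\mathcal E^3$ has three nonzero coordinates. If $\langle y,y\rangle=3$, then taking traces gives $y_i\bar y_i=1$ for all $i$. So the $y_i$ are roots of unity, and they lie in $\Z[\omega]$. But then
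$$
\langle y/\vartheta,v/\vartheta\rangle=(y_1+y_2+y_3-\sqrt2\,\vartheta y_3)/3\notin\mathcal E,
$$
which proves the claim.

At $\p$ we embed $A_2^3$ in $A_2^4\simeq U^4$. At the prime $3$ we have $A_2=[2]\oplus[6]$, so $A_2^3$ embeds primitively in $[2]^3\oplus U^3$. The last lattice is isomorphic to $L_3$, because $-8$ and $-2\varepsilon\eta=-2\sqrt2\,\varepsilon^2$ are both squares in $\F_9$. At the other primes $S$ is unimodular. We thus obtain a primitive sublattice $S\subset L$, and it contains no root of $L$ for the same reasons as before.

Since $S^*=\vartheta^{-1}S$, multiplication by $\omega$ acts trivially on $S^*/S$. It therefore extends by the identity on $S^\perp$ to an element of $\OO'(L)$. By Lemma \ref{point}, $S$ embeds primitively in $\Lambda_0$. Modulo $3$, this gives a subspace of codimension $2$ with a three-dimensional radical in a non-degenerate space, which is impossible.
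\end{proof}

\subsection{The field $\Q(\sqrt5)$: an edge with no vertex}
We keep the assumptions of Proposition \ref{list5}. The lattice $G$ has determinant $3-\varphi=\rho/\varphi^2$, and $G_\rho\simeq[2]\oplus[2\rho]$. At the prime $2$, the lattice $G$ is an anisotropic regular plane, and $A_2\simeq U$.

\begin{lemma}\label{split}
The lattice $L$ contains no system of roots with $q=1$ of type $4G$, $A_4+2G$ or $H_3+A_1+2G$.
\end{lemma}

\begin{proof}
The first two lattices and $H_4+2G$ have square determinant and are regular at every prime other than $\rho$. So they are split at these primes. Also $H_3+A_1$ spans the same space as $H_4$. If $V$ contained one of these spaces, no prime other than $\rho$ would be ramified, contrary to Proposition \ref{par}.
\end{proof}

\begin{proposition}\label{casea}
Case {\rm(a)} is impossible.
\end{proposition}

\begin{proof}
Here $L_\rho=[2]^4\oplus U^2\oplus[c\rho]$, with $c$ a unit. Write $[2\rho]^3=[c\rho]\oplus Z$, and embed $Z$ primitively in $U^2$. This embeds $3G+A_1$ in $L_\rho$. The orthogonal complement of $3G$ is $[2]\oplus[-1]Z$. It has rank $1$ modulo $\rho$, and it contains no primitive vector of $L'_\rho$. At the other primes we embed $3G+A_1$ in $M_0$. Proposition \ref{genus} gives an embedding in $L$.

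The orthogonal complement of $3G+A_1$ is a line of $\LL^8$. Since the chambers are compact, some mirror crosses this line. The roots at the crossing point form a finite system of rank $8$ containing $3G+A_1$. A component that contains a copy of $G$ has type $I_2(5)$, $I_2(10)$, $H_3$ or $H_4$.

If $H_3$ occurs, the system contains $H_3+A_1+2G$. Otherwise the roots orthogonal to $3G$ form a system $I_2(m)$ containing $A_1$. For these roots $q$ is prime to $\rho$, and their Gram determinant is divisible by $\rho$. This forces $m=5$: for $m=10$ the ratio of the values of $q$ on the two simple roots has odd valuation at $\rho$. So the system contains $4G$. Both outcomes contradict Lemma \ref{split}.
\end{proof}

\subsection{The field $\Q(\sqrt5)$: a face with too few corners}
In the remaining cases we apply Lemma \ref{GB}. We take
$$
R=G\oplus G\oplus A_2\quad\text{in cases (b), (c)},\qquad R=G\oplus G\oplus[\rho]A_2\quad\text{in case (d)}.
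$$

\subsubsection*{The embedding and the area}
At each prime we embed $R$ primitively in $M_0$, with one exception: at $\rho$ in case (d), we identify $[\rho]A_2$ with $[\varpi]M_1$. Each summand $[2\rho]$ of $G_\rho$ is placed in its own plane $U$. So is the non-unimodular summand of rank $1$ of $A_2$ at the prime $3$. In case (b) this is possible at $\rho$ because $[2]^2\oplus A_2\oplus U^2$ has the non-square determinant $12$, and so is isomorphic to $M_0$. By Lemma \ref{roots}, the roots of $L$ in $R$ are just those of the system $2G+A_2$.

Let $g_\p$ be the size of the orbit $O(T_\p)L_\p$. It is the number of ways of gluing $R_\p$ to $T_\p$ in the given position. By Proposition \ref{areaT},
$$
A=\frac1{60}\prod_\p g_\p w_\p .
$$
The factors are as follows.
\begin{itemize}
\item \emph{The prime $\rho$ in case {\rm(b)}.} Here $T_\rho$ is $[\rho]$ times a unimodular lattice. A gluing is an isometric embedding of a plane in a ternary space over $\F_5$. So $g_\p w_\p=120\cdot1$.
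\item \emph{The prime $\rho$ in cases {\rm(c), (d)}.} Here $T_\rho=[u]\oplus[\rho]U$. A gluing is an isometry between hyperbolic planes over $\F_5$. So $g_\p w_\p=8\cdot3=24$.
\item \emph{The prime $3$.} If it is good, then $g_\p=2$, and $g_\p w_\p$ is $10$ or $8$ according as $T_3$ is isotropic or not. If it is bad, a gluing is an isometric embedding of a line in a plane over $\F_9$, and $g_\p w_\p=(9\mp1)(9\pm1)/2=40$.
\item \emph{The prime $2$.} Here $R_2\simeq U^3$, so $g_\p=1$. If $2$ is good, then $w_\p=1$. If it is ramified, then $T_2$ is anisotropic and $w_\p=3/2$. If it is bad and unramified, then $b_2=1$ and $w_\p=5/2$.
\item \emph{Any other prime.} The factor is $1$ if the prime is good, and at least $5$ if it is bad.
\end{itemize}
Let $k\ge1$ be the number of bad primes other than $\rho$. Put $\Pi=\frac32\cdot5^{k-1}$ if $2$ is bad, and $\Pi=5^k$ otherwise. Then
\begin{equation}\label{Abound}
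A\ge16\,\Pi\quad\text{in case (b)},\qquad A\ge\tfrac{16}5\,\Pi\quad\text{in cases (c), (d)}.
\end{equation}

\subsubsection*{The possible corners}
Let $y,y'$ be the projections of $s,s'$ to $R^\perp$. Call a root \emph{attached} if it is joined to $2G$ in the diagram. By the list of elliptic diagrams, an attached root is joined by a simple edge to exactly one node of $2G$, and is orthogonal to $A_2$. It has $q(s)=1$ and $q(y)=(2-\varphi)/(3-\varphi)$. If at least one of $s,s'$ is attached, the diagram is one of the first five below.
$$
\begin{array}{c|l|c|c|c}
 & \text{diagram} & \text{Gram matrices} & \theta & \text{bound on the part of }B\\ \hline
1 & H_3+H_3+A_2 & 4 & \pi/2 & 2f\\
2 & H_4+G+A_2 & 4 & \pi/10 & 7.2\\
3 & H_3+G+A_3\ (\text{or }B_3) & 8 & \pi/2 & 4f\\
4 & H_3+G+H_3 & 8 & \pi/2 & 4f\\
5 & H_3+G+A_2+A_1 & 4\text{ for each }\beta & \pi/2 & 4f\text{ for each }\beta\\
6 & G+G+A_2+[2]G & 1 & \pi/5 & 6.4
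\end{array}
$$
In rows 3 and 4 the last component contains the given $A_2$. In row 5, $\beta=q(s')$ is a product of distinct bad primes. If $s'$ is joined to $A_2$ by an edge with label $4$, we replace it by the reflection in $s'$ of its neighbour in $A_2$. The new root completes $A_2$ to $A_3$ and defines the same side of the polygon. Thus the corners with $B_3$ are included in the count for $A_3$. Row 6 will arise in case (c). In the last column, $f=2$ if the prime $2$ is good and $f=1$ if it is bad.

To justify the last column we bound the numbers $f_\p$ of Lemma \ref{GB}.

Let $\p$ be odd. Every component of the diagram splits off from the lattice, except $G$ at $\rho$ and $A_2$ at $3$. If there is no exceptional component, the remaining summand has rank $1$ and is determined by the determinant. Then $f_\p\le1$. Suppose that there is exactly one exceptional component. After its unimodular part is split off too, a binary lattice remains. It contains a given vector $z$ such that $q(z)$ has valuation $1$. Either $z$ splits off, and the binary lattice is determined, or this lattice is unimodular. The ranks of $M_0$ and $M_1$ decide which alternative holds. In the second one the plane is hyperbolic, and exactly two of its unimodular lattices contain $z$. So $f_\p\le2$. Several exceptional components occur only in row 6 at $\rho$. There $T_\rho$ is determined by $s$ and $s'$, and there are $8$ gluings, so $f_\rho\le8$.

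Let $\p=2$. Since $R_2$ splits off, we have to count the lattices $T_2$ containing $y$ and $y'$.
\begin{itemize}
\item If $T_2$ is anisotropic, it is the unique maximal lattice of its space.
\item In rows 2 and 6, the vectors $y,y'$ span a summand of $T_2$, so again there is at most one choice.
\end{itemize}
In the other rows, $y$ and $y'$ are orthogonal and $q(y)$ is a unit. Identify the isotropic space of $T_2$, up to a scalar, with the matrices of trace zero in $M_2(K_2)$, and use the tree of maximal orders.
\begin{itemize}
\item If $2$ is bad, then $T_2=U\oplus[2u]$ corresponds to an edge of the tree. The reflection in $y$ interchanges the two isotropic lines of $U$ modulo $2$, so it reverses this edge. An automorphism of a tree reverses at most one edge, so $f_2\le1$.
\item If $2$ is good, then $T_2$ corresponds to a maximal order containing $y$ and $y'$. In row 3 we have $q(y')=2/3$. Then $y'$ generates the integers of a ramified extension and lies in two maximal orders. In rows 1, 4 and 5, $q(y')$ is a unit. Then $y,y'$ generate an order of reduced discriminant $4$ in which all traces are even. The maximal orders containing it form a subtree. If this subtree contained a path of length $2$, the order would be an Eichler order and would have an element of trace $1$. So $f_2\le2$.
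\end{itemize}
Multiplying the number of Gram matrices by $f_\rho f_3f_2\,(\pi-\theta)/2\pi$ gives the last column. For example, row 2 gives $4\cdot2\cdot2\cdot\frac9{20}=7.2$.

\begin{proposition}\label{casebcd}
Cases {\rm(b)}, {\rm(c)} and {\rm(d)} are impossible.
\end{proposition}

\begin{proof}
In each case we show that $A\ge B$, contrary to Lemma \ref{GB}.

\emph{Case {\rm(b)}.} Suppose that $s$ is not attached. Then $y\in T_\rho$, so $\rho\mid q(y)$. If $s$ were joined to $A_2$, then $q(y)$ would be $2/3$ or $(2-\varphi)/3$. Hence $s$ is orthogonal to $R$, and $\rho\mid q(s)$.

The lattice $T_\rho\cap L'_\rho$ has one Jordan constituent of rank $1$ and scale $\rho$, and one of scale $\rho^3$. If neither root were attached, the Gram determinant $4q(s)q(s')\sin^2(\pi/m)$ of $s,s'$ would be divisible by $\rho^4$. This is impossible. Therefore only row 1, and row 5 with $\rho\mid\beta$, can occur. Hence
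$$
B\le f(2+4\cdot2^k)<16\,\Pi\le A .
$$

\emph{Case {\rm(c)}.} Here $k=2$. Suppose first that neither root is attached. The complement of $2G$ has rank $3$ modulo $\rho$. So the diagram formed by $A_2,s,s'$ has Gram determinant divisible by $\rho$. Since $q$ is prime to $\rho$ on every root, this diagram is $A_4$ or $A_2+[\beta]G$. Lemma \ref{split} excludes $A_4$.

The value $\beta=1$ is also impossible. The lattice $3G+A_2$ has a three-dimensional radical modulo $\rho$, so it cannot be primitive in $L_\rho$. Thus $L$ contains a vector representing a nonzero isotropic class in $(G^*/G)^3$. The form $x_1^2+x_2^2+x_3^2$ over $\F_5$ vanishes at a nonzero vector only if exactly two coordinates are nonzero, with ratio $\pm2$. Such a class is represented by $w+w'/\varphi$, where $w,w'$ are fundamental weights, up to sign, of two copies of $G$. This vector has
$$
q=(1+\varphi^{-2})/(3-\varphi)=1 .
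$$
It is a root lying in the span of the simple roots of a vertex but not in their root system, a contradiction.

If $\beta\neq1$, then $b_\p\ge2$ for every $\p\mid\beta$. Hence $\beta=2$ and $b_2=2$, and we get row 6. Row 2 requires $b_2\le1$. So rows 2 and 6 together contribute at most $7.2$.

In rows 3, 4 and 5, write the root lattice as $H_3\oplus G\oplus X$. At $\rho$, the summand $[2\rho]$ of $G$ lies in a hyperbolic plane complementary to $H_3\oplus[2]\oplus X$. Since $\det H_3=2/\varphi^2$ and $-1$ is a square modulo $\rho$, we obtain
\begin{equation}\label{sign}
\det M_0=\det X\quad\text{up to squares modulo }\rho .
\end{equation}
In these rows $\det X$ is $4$, $2/\varphi^2$ and $6\beta$, respectively. Since $2$ is not a square modulo $\rho$, rows 3 and 4 exclude each other. For the same reason, if $2$ is bad, only two of the four values of $\beta$ are allowed. Using \eqref{Abound}, we get
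\begin{align*}
B&\le7.2+2+4+8=21.2<24\le A &&\text{if $2$ is bad},\\
B&\le7.2+2(2+4+16)=51.2<80\le A &&\text{if $2$ is good}.
\end{align*}

\emph{Case {\rm(d)}.} Let $p\in\{2,3\}$ be the other bad prime. If $\rho\mid q(s)$, then $s\in L'_\rho$, so $y\in\rho T_\rho$ and $\rho^2\mid q(y)$. But $q(y)/q(s)$ is one of $1$, $2/3$, $1/3$, $(2-\varphi)/3$, so this is impossible. Hence $q(s)$ and $q(s')$ are prime to $\rho$, and both roots are orthogonal to $[\rho]A_2$.

If neither root is attached, they span a copy of $G$, because $T$ has rank $1$ modulo $\rho$ and $b_p=1$. Then $3G$ lies in the unimodular lattice $M_0$ of rank $7$, and we get an extra root as in case (c). So only rows 1, 2 and 5 remain.

Rows 5 and 2 give a sublattice $H_3\oplus G\oplus[2\beta]$ of $M_0$, with $\beta=1$ in row 2. Hence \eqref{sign} holds with $X=[2\beta]$. Now $\det L=-2\varphi p\rho^2$ up to the square of a unit, and $\varphi\equiv3\pmod\rho$. Therefore
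$$
\det M_0=-2\varphi p/3\equiv-2p\pmod\rho,
$$
which is a square for both values of $p$. So $\beta$ is not a square modulo $\rho$. This excludes row 2 and forces $\beta=p$ in row 5. Hence $B\le6f$.

If $p=3$, then $B\le12<16\le A$. If $p=2$, then $T$ is anisotropic at $2$ and isotropic at every prime other than $2$ and $3$. By the last assertion of Proposition \ref{areaT}, it is isotropic at $3$ as well. Thus
$$
A=\tfrac1{60}\cdot24\cdot10\cdot\tfrac32=6\ge B .\qedhere
$$
\end{proof}

\subsection{End of the proof}
Let $V$ contain a reflective lattice of rank $9$ over $K\ne\Q$. By Proposition \ref{red} we may take the lattice to be reduced. Propositions \ref{field} and \ref{no2} show that $K=\Q(\sqrt5)$. By Propositions \ref{list5}, \ref{casea} and \ref{casebcd}, no prime is ramified in $V$. By Proposition \ref{par}, the space $V$ is therefore similar to $L_B\otimes K$. The automorphism groups of lattices in similar spaces are commensurable up to conjugacy. This proves Theorem \ref{t2}. \qed

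\begin{thebibliography}{99}

\bibitem{ABSW} I.~Agol, M.~Belolipetsky, P.~Storm, K.~Whyte, \emph{Finiteness of arithmetic hyperbolic reflection groups}, Groups Geom. Dyn. 2 (2008).

\bibitem{All12} D.~Allcock, \emph{The reflective Lorentzian lattices of rank $3$}, Mem. Amer. Math. Soc. 220 (2012).

\bibitem{Bel16} M.~Belolipetsky, \emph{Arithmetic hyperbolic reflection groups}, Bull. Amer. Math. Soc. 53 (2016).

\bibitem{Bog19} N.\,V.~Bogachev, \emph{Classification of $(1,2)$-reflective anisotropic hyperbolic lattices of rank $4$}, arXiv:1903.08147.

\bibitem{BK21} N.~Bogachev, A.~Kolpakov, \emph{On faces of quasi-arithmetic Coxeter polytopes}, arXiv:2002.11445.

\bibitem{Bor81} A.~Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).

\bibitem{BT} F.~Bruhat, J.~Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local. II}, Bull. Soc. Math. France 115 (1987).

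\bibitem{Bug92} V.\,O.~Bugaenko, \emph{Arithmetic crystallographic groups generated by reflections, and reflective hyperbolic lattices}, Adv. Soviet Math. 8 (1992).

\bibitem{Ess96} F.~Esselmann, \emph{\"Uber die maximale Dimension von Lorentz-Gittern mit coendlicher Spiegelungsgruppe}, J. Number Theory 61 (1996).

\bibitem{Kol26} A.~Kolpakov, \emph{Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes}, arXiv:2611.31913.

\bibitem{Ma17} S.~Ma, \emph{Finiteness of $2$-reflective lattices of signature $(2,n)$}, Amer. J. Math. 139 (2017).

\bibitem{Mark} A.~Mark, \emph{The classification of rank $3$ reflective hyperbolic lattices over $\Z[\sqrt2]$}, thesis, University of Texas at Austin, 2015.

\bibitem{Mcl26} J.~Mcleod, \emph{Reflective hyperbolic lattices of rank $3$ over $\Z[\varphi]$ and $\Z[\frac{1+\sqrt{13}}2]$}, arXiv:2612.03632.

\bibitem{NRS} G.~Nebe, E.\,M.~Rains, N.\,J.\,A.~Sloane, \emph{The invariants of the Clifford groups}, Des. Codes Cryptogr. 24 (2001).

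\bibitem{Nik07} V.\,V.~Nikulin, \emph{Finiteness of the number of arithmetic groups generated by reflections in Lobachevsky spaces}, Izv. Math. 71 (2007).

\bibitem{OM} O.\,T.~O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem{Rai22} J.~Raimbault, \emph{Coxeter polytopes and Benjamini--Schramm convergence}, arXiv:2209.03002.

\bibitem{SW92} R.~Scharlau, C.~Walhorn, \emph{Integral lattices and hyperbolic reflection groups}, Ast\'erisque 209 (1992).

\bibitem{Sie} C.\,L.~Siegel, \emph{Indefinite quadratische Formen und Funktionentheorie. I, II}, Math. Ann. 124 (1951/52).

\bibitem{Tur17} I.~Turkalj, \emph{Reflective Lorentzian lattices of signature $(5,1)$}, thesis, Technische Universit\"at Dortmund, 2017.

\bibitem{Vin67} E.\,B.~Vinberg, \emph{Discrete groups generated by reflections in Lobachevskii spaces}, Mat. Sb. 72 (1967).

\bibitem{Vin84} E.\,B.~Vinberg, \emph{The absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension}, Trudy Moskov. Mat. Obshch. 47 (1984).

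\bibitem{Voi} J.~Voight, \emph{Enumeration of totally real number fields of bounded root discriminant}, Lecture Notes in Comput. Sci. 5011, Springer, 2008.

\bibitem{Weil} A.~Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).

\end{thebibliography}

\end{document}
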